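\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\D}{\nabla}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Bernoulli's law for steady Euler flows:\\ the sharp Sobolev exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the Sobolev exponent at which finite energy weak solutions of the steady incompressible Euler equations in dimension $n\geq 3$ obey Bernoulli's law. The law holds for every solution $u\in L^2\cap W^{1,q}$ with $q\geq \frac{2(n-1)}{n+1}$, endpoint included, and it can fail for every smaller $q\geq1$. In three dimensions the threshold is $W^{1,1}$, and there are counterexamples in $W^{s,1}$ for all $s<1$. We assume neither that the velocity is bounded nor that the pressure is a function. It follows that steady three-dimensional flows in $W^{1,1}\cap L^3$ satisfy the local energy balance, and that the same exponent separates rigidity from the $h$-principle. The proof recovers the pressure along almost every line from the balance of momentum in thin pipes.
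\end{abstract}

\section{Introduction}

The steady motion of an ideal incompressible fluid in an open set $U\subset\R^n$, under a force $f$, is governed by
\begin{equation}\label{euler}
\dv(u\otimes u)+\D p=f,\qquad \dv u=0 .
\end{equation}
For smooth solutions the first equation can be rewritten in terms of the Bernoulli function $B=p+\frac12|u|^2$ as
\begin{equation}\label{lamb}
\partial_iB=f_i+u_j(\partial_iu_j-\partial_ju_i),
\end{equation}
where repeated indices are summed. The last term is antisymmetric in the derivatives of $u$, so $u\cdot\D B=f\cdot u$. When $f=0$ this is Bernoulli's law: $B$ is constant along streamlines. The problem considered here is to find how much regularity a weak solution needs for this law to survive.

Throughout, $n\geq3$ and $f\in L^1_{loc}(U,\R^n)$. A \emph{weak solution} is a field $u\in L^2_{loc}(U,\R^n)$, together with a distribution $p$, such that \eqref{euler} holds in the sense of distributions. Since $u\otimes u$ is only locally integrable, $p$ need not be a function. However, its averages over cubes of side $h$ converge locally in measure as $h\to0$, see appendix \ref{pressure}. We denote the limit by $\bar p$; it equals $p$ whenever $p\in L^1_{loc}$. We set
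$$B:=\bar p+\tfrac12|u|^2 .$$
An unforced weak solution \emph{obeys Bernoulli's law} if
\begin{equation}\label{law}
\dv\big(\beta(B)u\big)=0\qquad\text{for all }\beta\in C^1_b(\R),
\end{equation}
where $C^1_b$ means that $\beta$ and $\beta'$ are bounded and continuous. This is the renormalised form of the law, in the sense of DiPerna--Lions \cite{DL}. It makes sense for every weak solution. If $Bu\in L^1_{loc}$, it implies the local energy balance $\dv(Bu)=0$.

\subsection{Conservation for Sobolev solutions}

For plane and axially symmetric flows in $W^{1,2}$, a fine version of Bernoulli's law is a main ingredient in the solution of Leray's problem by Korobkov--Pileckas--Russo \cite{KPR}, see also \cite{Kor}. That version is formulated through a stream function, which is not available for general flows in higher dimensions.

Without symmetry, the energy balance is usually derived from commutator estimates \cite{CET,DR,CCFS}. These ask for one third of a derivative in $L^3$, which in the scale $W^{1,q}$ means $q\geq\frac{3n}{n+2}$, or $q\geq\frac95$ in three dimensions. For bounded solutions, De Rosa--Inversi \cite{DI} proved the energy balance in $BV$, see also \cite{Inv}. All of these results apply to time-dependent flows.

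For steady flows there is also an elementary argument when $q\geq\frac{2n}{n+1}$, that is $q\geq\frac32$ in three dimensions. In this range $|u||\D u|\in L^1_{loc}$ by the Sobolev inequality. Hence $p\in W^{1,1}_{loc}$, the identity \eqref{lamb} holds almost everywhere, and \eqref{law} follows by truncation. Below this exponent $u\cdot\D u$ need not be integrable. There is then no evident relation between this pointwise expression and the distribution $\dv(u\otimes u)$.

\subsection{Flexible solutions}

At low regularity, weak solutions can be produced in abundance by convex integration. Choffrut--Sz\'ekelyhidi \cite{CS} proved an $h$-principle for bounded steady solutions. Control of a full derivative comes from concentrating the Mikado flows of Daneri--Sz\'ekelyhidi \cite{DS} on thin tubes, as was done by Modena--Sz\'ekelyhidi \cite{MS} for the transport equation and by Luo \cite{Luo} for the steady Navier--Stokes equations with $n\geq4$. A tube of unit energy becomes small in $W^{1,q}$ as it is concentrated exactly when $q$ is less than
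$$q_n:=\frac{2(n-1)}{n+1}.$$
Since $q_3=1$, this gives no control of the gradient in three dimensions.

In related problems the restriction has been overcome by better building blocks. Buckmaster--Vicol \cite{BV} used oscillations in time to construct three-dimensional Navier--Stokes flows with integrable vorticity. Burczak--Modena--Sz\'ekelyhidi \cite{BMS} reached every $q<\frac{2n}{n+2}$ for time-dependent power-law fluids. Cheskidov--Luo \cite{CL} used the viscous term to construct \emph{steady} Navier--Stokes flows on $\T^3$, by an iteration whose increments are arbitrarily small in $W^{1,1}$; see also \cite{Zhao}. For the steady Euler equations, the range
$$q_n\leq q<\frac{2n}{n+1}$$
has to our knowledge remained undecided.

\subsection{Statement of results}

We show that Bernoulli's law holds in the whole of this range.

\begin{theorem}\label{Main}
Let $n\geq3$ and let $(u,p)$ be a weak solution of \eqref{euler} with $u\in W^{1,q_n}_{loc}(U,\R^n)$ and $f\cdot u\in L^1_{loc}(U)$. Then
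$$\dv\big(\beta(B)u\big)=\beta'(B)\,f\cdot u\qquad\text{for all }\beta\in C^1_b(\R).$$
If moreover $Bu\in L^1_{loc}(U)$, then $\dv(Bu)=f\cdot u$.
\end{theorem}

Thus every unforced steady flow in three dimensions with finite energy and integrable gradient obeys Bernoulli's law. The exponent $q_n$ is smaller than $\frac{2n}{n+2}$, so the theorem covers a range in which $W^{1,q}$ does not embed in $L^2$.

Write $\T^n=\R^n/\Z^n$. By \cite{DL}, a divergence free field $u\in W^{1,1}(\T^n,\R^n)$ has a unique measure preserving flow $X_t$. For $\theta_0\in L^\infty$, the only bounded solution of $\partial_t\theta+\dv(\theta u)=0$ with initial value $\theta_0$ is $\theta_0\circ X_{-t}$.

\begin{cor}\label{energy}
Let $(u,p)$ be a weak solution with $f=0$ and $u\in W^{1,q_n}_{loc}$.
\begin{enumerate}
\item If $u\in L^3_{loc}$, then $p\in L^{3/2}_{loc}$ and $\dv\big((p+\frac12|u|^2)u\big)=0$.
\item If the solution is defined on $\T^n$, then $B\circ X_t=B$ almost everywhere, for every $t$.
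\end{enumerate}
\end{cor}

For $n=3$ the first statement concerns the space $W^{1,1}\cap L^3$, whose elements need not have any fractional differentiability in $L^3$.

The next theorem shows that Theorem \ref{Main} is sharp. Its proof follows the scheme of \cite{MS,Luo}, and we claim no novelty for the method. We give it in full because we need the exact range of exponents and control of the pressure.

\begin{theorem}\label{flex}
Let $n\geq3$, $1\leq q<2$ and $0<s\leq1$, with
\begin{equation}\label{range}
s<(n-1)\Big(\frac1q-\frac12\Big).
\end{equation}
Let $v\in C^\infty(\T^n,\R^n)$ be divergence free, let $P\in C^\infty(\T^n)$ and let $\epsilon>0$. Then there is an unforced weak solution with $u\in L^2\cap W^{s,q}(\T^n,\R^n)$ and $p\in L^1(\T^n)$ such that
$$\|u-v\|_{W^{s,q}}+\|p-P\|_{L^1}<\epsilon .$$
In particular there are unforced weak solutions in $L^2\cap W^{s,q}$ which violate \eqref{law}.
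\end{theorem}

For $s=1$, condition \eqref{range} reads $q<q_n$. For $n=3$ and $q=1$ it reads $s<1$. The same exponent governs the $h$-principle.

\begin{cor}\label{closure}
Let $n\geq3$ and $1\leq q<\infty$. Let $\mathcal S_q$ be the closure in $W^{1,q}(\T^n,\R^n)$ of the set of velocities of unforced weak solutions in $L^2\cap W^{1,q}$.
\begin{enumerate}
\item If $q<q_n$, then $\mathcal S_q$ contains every divergence free field in $W^{1,q}$.
\item If $q\geq q_n$, then every smooth field in $\mathcal S_q$ is the velocity of a classical solution.
\end{enumerate}
\end{cor}

The second statement requires no uniform bound on the energy of the approximating solutions. It shows that no choice of building blocks can give an $h$-principle in $W^{1,1}(\T^3)$ for the steady Euler equations, in contrast with the viscous construction of \cite{CL}.

\begin{remark}
The sharpness in Theorem \ref{flex} concerns \eqref{law} in the class of finite energy. We do not claim that the solutions constructed there lie in $L^3$, nor that $q_n$ is optimal in the first part of Corollary \ref{energy}. We do not treat $BV$ velocities, so our results and those of \cite{DI} are independent. For $n=3$, Theorem \ref{Main} applies if the vorticity is locally in $L\log L$, since then $\D u\in L^1_{loc}$. We do not know whether integrable vorticity is enough.
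\end{remark}

The main step towards Theorem \ref{Main} is to prove that $\bar p$ is absolutely continuous on almost every line, with the derivative predicted by the classical equations. To see the difficulty, surround a segment by a pipe of width $h$. The momentum equation expresses the drop of pressure along the pipe through the flux of $u\otimes u$ across its wall, divided by the area $h^{n-1}$ of a cross section. If $u$ is truncated at a large height, the truncated tensor belongs to $W^{1,1}$ and contributes the expected term. The remainder vanishes on most segments, but it is merely integrable. As the wall has area of order $h^{n-2}$, the obvious estimate for its contribution loses a factor $h^{-1}$.

We recover this factor from the Sobolev inequality on the wall itself, for $q_n$ is exactly the exponent at which $W^{1,q}(\R^{n-1})$ embeds in $L^2(\R^{n-1})$. Gaining a dimension by working on hypersurfaces is a known device in elliptic regularity, see for instance Bella--Sch\"affner \cite{BS}. The form we need is the following. Write $x=(x_1,x')\in\R\times\R^{n-1}$ and $Q_h'=(-\frac h2,\frac h2)^{n-1}$.

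\begin{lemma}\label{wall}
Let $n\geq3$ and $z\in W^{1,q_n}(\R^n)$. Let $J\subset\R$ be a bounded open interval and $E\subset\R^{n-1}$ a bounded measurable set, with $z=0$ almost everywhere on $J\times E$. Then
$$\omega_h(x'):=h^{1-n}\int_{J\times(x'+\partial Q_h')}z^2\,d\Hm^{n-1}$$
tends to zero in measure on $E$ as $h\to0$.
\end{lemma}

By Fubini's theorem, $\omega_h$ is defined almost everywhere independently of the Borel representative chosen for $z$.

\section{Proof of Theorem \ref{Main} and Corollary \ref{energy}}

We deduce the theorem from the following proposition, which is proved in section \ref{plines}.

\begin{prop}\label{lines}
Let $(u,p)$ be a weak solution of \eqref{euler} with $u\in W^{1,q_n}_{loc}(U,\R^n)$, and let $1\leq i\leq n$. On almost every line parallel to $e_i$, the function $\bar p$ agrees almost everywhere in $U$ with a locally absolutely continuous function, whose derivative is
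$$f_i-u\cdot\D u_i .$$
\end{prop}

This derivative is locally integrable on almost every line, because $u$ is locally bounded on almost every line. It need not be locally integrable in $U$.

\begin{proof}[Proof of Theorem \ref{Main}]
By Proposition \ref{lines} and appendix \ref{sobolev}, on almost every line parallel to $e_i$ both $u$ and $B$ have locally absolutely continuous representatives. The derivative of $B$ along such a line is given by \eqref{lamb}.

Fix a smooth function $\eta:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $M\geq1$ set
$$\eta_M:=\eta(|u|/M),\qquad \Psi:=\beta(B)\,\eta_M\,u .$$
The field $\Psi$ is bounded. On almost every line parallel to $e_i$ it has a locally absolutely continuous representative, with derivative
\begin{equation}\label{dpsi}
\beta(B)\,\partial_i(\eta_Mu)+\beta'(B)\,\big(f_i+u_j(\partial_iu_j-\partial_ju_i)\big)\,\eta_Mu .
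\end{equation}
Since $|u|\leq2M$ wherever $\eta_M\neq0$, this expression is bounded by $C(M,\beta)(|\D u|+|f|)$, which is locally integrable in $U$. Hence $\Psi\in W^{1,1}_{loc}$, and \eqref{dpsi} is its weak derivative $\partial_i\Psi$.

We take the trace, using $\dv u=0$ and $u_iu_j(\partial_iu_j-\partial_ju_i)=0$. This gives
\begin{equation}\label{divpsi}
\dv\Psi=\beta(B)\,u\cdot\D\eta_M+\beta'(B)\,\eta_M\,f\cdot u .
\end{equation}
With $C$ independent of $M$ we have
$$|u\cdot\D\eta_M|\leq C|\D u|\,\mathbf 1_{\{|u|\geq M\}},$$
which tends to zero in $L^1_{loc}$ as $M\to\infty$. Moreover $\Psi\to\beta(B)u$ and $\eta_Mf\cdot u\to f\cdot u$ in $L^1_{loc}$. Passing to the limit in \eqref{divpsi} proves the first assertion.

For the second, take $\beta_k(t)=k\arctan(t/k)$. Then $|\beta_k(t)|\leq|t|$ and $0\leq\beta_k'\leq1$, while $\beta_k(t)\to t$ and $\beta_k'(t)\to1$ as $k\to\infty$. The conclusion follows by dominated convergence.
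\end{proof}

\begin{proof}[Proof of Corollary \ref{energy}]
If $u\in L^3_{loc}$, then $\bar p=p\in L^{3/2}_{loc}$ by Lemma \ref{pbar}. Thus $Bu\in L^1_{loc}$ and Theorem \ref{Main} applies.

On the torus, Theorem \ref{Main} shows that $\theta=\arctan B$ is a bounded, time-independent solution of $\partial_t\theta+\dv(\theta u)=0$. By the uniqueness theorem quoted above, $\theta=\theta\circ X_{-t}$ almost everywhere for each $t$. The claim follows because $\arctan$ is injective.
\end{proof}

\section{Proof of Proposition \ref{lines}}\label{plines}

Let $Q_h=(-\frac h2,\frac h2)^n$. For a function or distribution $F$ write
$$F_h:=F\ast\big(h^{-n}\mathbf 1_{Q_h}\big).$$
If $F\in L^1_{loc}$, then $F_h\in W^{1,1}_{loc}$. Indeed, for almost every $x$ the derivative $\partial_jF_h(x)$ is $h^{-n}$ times the difference of the integrals of $F$ over the two faces of $x+Q_h$ orthogonal to $e_j$.

\begin{proof}[Proof of Proposition \ref{lines}]
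We may take $i=1$. It suffices to argue in a box $I\times Q'$, where $I$ and $J$ are open intervals with $\bar I\subset J$, the set $Q'\subset\R^{n-1}$ is an open cube, and $\bar J\times\overline{Q'}$ is a compact subset of $U$. We always take $h$ so small that $I+[-h,h]\subset J$ and that all averages below are defined.

For a positive integer $M$ define
$$u^M:=\min\{1,M/|u|\}\,u,\qquad S:=u\otimes u-u^M\otimes u^M,\qquad z:=\big(|u|-\tfrac M2\big)_+ .$$
Then $u^M$ and $z$ belong to $W^{1,q_n}_{loc}$. Since $u^M$ is bounded, $u^M\otimes u^M\in W^{1,1}_{loc}$, and so
$$g:=f_1-\partial_j(u_1^Mu^M_j)\in L^1_{loc}(U).$$
Where $|u|\geq M$ we have $|u|\leq2z$. Therefore
\begin{equation}\label{Sz}
|S|=\big(|u|^2-M^2\big)_+\leq4z^2 .
\end{equation}

Consider the set of lines on which the truncation has no effect,
$$E_M:=\big\{x'\in Q' : |u(t,x')|\leq\tfrac M2\text{ for almost every }t\in J\big\}.$$
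The field $u$ is essentially bounded on $J\times\{x'\}$ for almost every $x'$, so the sets $E_M$ cover $Q'$ up to a null set. Almost everywhere on $J\times E_M$ we have $u^M=u$, and hence $\D u^M=\D u$. Using $\dv u=0$ we obtain
\begin{equation}\label{good}
z=0,\qquad S=0,\qquad g=f_1-u\cdot\D u_1\qquad\text{a.e. on }J\times E_M .
\end{equation}
It is enough to prove the conclusion for almost every $x'\in E_M$, with $M$ fixed.

The first component of the momentum equation reads
$$\partial_1(p+S_{11})=g-\sum_{j\geq2}\partial_jS_{1j}.$$
Set $G_h:=p_h+(S_{11})_h$. Averaging the full momentum equation shows that $\D p_h\in L^1_{loc}$, so $G_h\in W^{1,1}(I\times Q')$. Averaging the last display gives
\begin{equation}\label{avg}
\partial_1G_h=g_h-\sum_{j\geq2}\partial_j(S_{1j})_h .
\end{equation}

We now use the formula for the derivative of a cube average. For almost every $x'\in Q'$, Fubini's theorem and \eqref{Sz} give
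\begin{align*}
\sum_{j\geq2}\int_I|\partial_j(S_{1j})_h(t,x')|\,dt
&\leq h^{-n}\int_I\int_{(t-\frac h2,t+\frac h2)\times(x'+\partial Q'_h)}|S|\,d\Hm^{n-1}\,dt\\
&\leq h^{1-n}\int_{J\times(x'+\partial Q'_h)}|S|\,d\Hm^{n-1}\\
&\leq4\,\omega_h(x'),
\end{align*}
where $\omega_h$ is as in Lemma \ref{wall}. Together with \eqref{avg} this yields
\begin{equation}\label{key}
\int_I|\partial_1G_h-g|(t,x')\,dt\leq\int_I|g_h-g|(t,x')\,dt+4\,\omega_h(x').
\end{equation}

The first term on the right tends to zero in $L^1(Q')$. The second tends to zero in measure on $E_M$. This follows from \eqref{good} and Lemma \ref{wall}, applied to the product of $z$ with a cut-off function equal to one near $\bar J\times\overline{Q'}$. Finally, by Lemma \ref{pbar}, $G_h\to\bar p+S_{11}$ in measure on $I\times Q'$.

Choose a sequence $h_k\to0$ along which all three convergences hold almost everywhere. Then the following statements hold for almost every $x'\in E_M$.
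\begin{itemize}
\item Each function $G_{h_k}(\cdot,x')$ belongs to $W^{1,1}(I)$.
\item By \eqref{key}, their derivatives converge to $g(\cdot,x')$ in $L^1(I)$.
\item By \eqref{good}, they converge to $\bar p(\cdot,x')$ almost everywhere on $I$.
\end{itemize}
It follows that $\bar p(\cdot,x')\in W^{1,1}(I)$, with derivative $g(\cdot,x')$. By \eqref{good} this derivative is $f_1-u\cdot\D u_1$.
\end{proof}

\section{Proof of Lemma \ref{wall}}

\begin{proof}[Proof of Lemma \ref{wall}]
Write $q=q_n$, so that
\begin{equation}\label{exp}
\frac1q-\frac1{n-1}=\frac12,\qquad\frac2q=\frac{n+1}{n-1}>1 .
\end{equation}
It suffices to treat separately each of the $2(n-1)$ faces of $Q_h'$. Let $\Sigma_h$ be one of them; it is a cube of dimension $n-2$ and side $h$. Set
$$W:=J\times(x'+\Sigma_h).$$
For almost every $x'$, the restriction of $z$ to the hyperplane containing $W$ belongs to $W^{1,q}(\R^{n-1})$, and its gradient is bounded by the restriction of $|\D z|$.

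Assume $h<|J|$ and divide $J$ into intervals of length between $h$ and $2h$. This divides $W$ into boxes $D$ of dimension $n-1$, all of whose sides lie between $h$ and $2h$. By \eqref{exp} and scaling, the Sobolev inequality on $D$ takes the form
$$\int_Dz^2\,d\Hm^{n-1}\leq C(n)\left(\int_D\big(|\D z|^q+h^{-q}|z|^q\big)\,d\Hm^{n-1}\right)^{2/q}.$$
Since $2/q>1$, summing over the boxes gives the same inequality with $W$ in place of $D$, and with the same constant. Define
$$A_h(x'):=h^{2-n}\int_{\Sigma_h}\int_J\big(|\D z|^q+h^{-q}|z|^q\big)(t,x'+y')\,dt\,d\Hm^{n-2}(y').$$
We have shown that
\begin{equation}\label{wallA}
h^{1-n}\int_Wz^2\,d\Hm^{n-1}\leq Ch^{1-n}\big(h^{n-2}A_h(x')\big)^{2/q}=Ch^{\frac{n-3}{n-1}}A_h(x')^{2/q}.
\end{equation}
The last power of $h$ is nonnegative, so it remains to prove that $A_h\to0$ in $L^1(E)$.

Let $Z=J\times E$. Almost everywhere on $Z$ we have $z=0$, and hence also $\D z=0$. For each $y\in\R^n$ and almost every $x\in Z$,
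$$|z(x+y)|=|z(x+y)-z(x)|\leq|y|\int_0^1|\D z|(x+\tau y)\,d\tau .$$
We apply this with $y=(0,y')$ and $y'\in\Sigma_h$, so that $|y|\leq\sqrt n\,h$. Since $\Hm^{n-2}(\Sigma_h)=h^{n-2}$, Jensen's inequality and Fubini's theorem give
$$\int_EA_h\,dx'\leq C(n)\sup_{|y|\leq\sqrt n\,h}\int_Z|\D z|^q(x+y)\,dx .$$
By continuity of translations in $L^1$, the supremum tends to $\int_Z|\D z|^q=0$ as $h\to0$. Together with \eqref{wallA} this proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{flex} and Corollary \ref{closure}}

We call $(u,p,R)$ an \emph{approximate solution} if $u$, $p$ and the symmetric matrix field $R$ are smooth on $\T^n$ and satisfy
$$\dv(u\otimes u+pI)=\dv R,\qquad\dv u=0 .$$
Matrices are measured in the Frobenius norm. The iteration rests on the next proposition, which is proved in section \ref{pstep}.

\begin{prop}\label{step}
Let $s$ and $q$ be as in Theorem \ref{flex}. Let $(u,p,R)$ be an approximate solution and let $\rho$ be a smooth function with $\rho>n|R|$ everywhere. For every $\delta>0$ there is an approximate solution $(u+w,\,p-\rho,\,R')$ such that
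$$\|w\|_{L^2}^2\leq2(n+1)\|\rho\|_{L^1},\qquad\|w\|_{W^{s,q}}+\|R'\|_{L^1}\leq\delta .$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{flex}]
Fix $\delta>0$ and put $\delta_j=4^{-j}\delta$. The triple $(v,P,v\otimes v+PI)$ is an approximate solution. Apply Proposition \ref{step} to it with $\rho$ a large constant, and add this constant back to the pressure. We obtain an approximate solution $(u_1,p_1,R_1)$ with
$$p_1=P,\qquad\|u_1-v\|_{W^{s,q}}+\|R_1\|_{L^1}\leq\delta_1 .$$

Suppose that $(u_j,p_j,R_j)$ has been constructed, with $\|R_j\|_{L^1}\leq\delta_j$. The smooth function $\rho_j=n(\delta_j^2+|R_j|^2)^{1/2}$ satisfies $\rho_j>n|R_j|$ and $\|\rho_j\|_{L^1}\leq2n\delta_j$. Proposition \ref{step} provides $(u_{j+1},p_{j+1},R_{j+1})$ with
$$\|u_{j+1}-u_j\|_{L^2}\leq C\delta_j^{1/2},\qquad\|p_{j+1}-p_j\|_{L^1}\leq2n\delta_j,$$
$$\|u_{j+1}-u_j\|_{W^{s,q}}+\|R_{j+1}\|_{L^1}\leq\delta_{j+1}.$$
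Thus $u_j$ converges in $L^2\cap W^{s,q}$, the pressures $p_j$ converge in $L^1$, and $R_j\to0$ in $L^1$. The limit $(u,p)$ is a weak solution, and
$$\|u-v\|_{W^{s,q}}+\|p-P\|_{L^1}\leq C(n)\delta .$$
This proves the first assertion.

For the second, take $v=e_1$ and $P=\sin(2\pi x_1)$, and let $(u_\epsilon,p_\epsilon)$ be the corresponding solutions. As $\epsilon\to0$ we have $u_\epsilon\to e_1$ in $L^1$, and their Bernoulli functions $B_\epsilon$ converge to $P+\frac12$ in measure. Therefore
$$\arctan(B_\epsilon)\,u_\epsilon\longrightarrow\arctan\big(\sin(2\pi x_1)+\tfrac12\big)\,e_1\qquad\text{in }L^1 .$$
The limit is not divergence free. Hence \eqref{law} fails with $\beta=\arctan$ for all small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{closure}]
The first statement follows from Theorem \ref{flex} with $s=1$, after mollifying the given field.

For the second, let $v$ be smooth and let $u_k\to v$ in $W^{1,q}$, where the $u_k$ are weak solutions. Then $\dv v=0$. After passing to a subsequence we may assume that $\sum_k\|u_k-v\|_{W^{1,1}}<\infty$. By Fubini's theorem, on almost every line parallel to a coordinate axis we have $\D u_k\to\D v$ in $L^1$ and $u_k\to v$ in $L^\infty$. Consequently $u_k\cdot\D u_k\to v\cdot\D v$ in $L^1$ on these lines.

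Fix $i\neq j$ and $a,b\in\R$, and consider the rectangle with a corner at $x$ and sides $ae_i$ and $be_j$. For almost every $x$, Proposition \ref{lines} shows that the line integral of $u_k\cdot\D u_k$ along each side is minus the difference of the values of $\bar p_k$ at its ends. The circulation of $u_k\cdot\D u_k$ around the rectangle is therefore zero for every $k$.

It follows that the circulation of $v\cdot\D v$ is zero for almost every $x$, and by continuity for every $x$. Thus $v\cdot\D v$ is curl free. Being equal to $\dv(v\otimes v)$, it also has mean zero, so it is the gradient of a smooth function on $\T^n$.
\end{proof}

\section{Proof of Proposition \ref{step}}\label{pstep}

\begin{proof}[Proof of Proposition \ref{step}]
Let $\Lambda$ be the set consisting of the unit vectors $e_i$ and $(e_i\pm e_j)/\sqrt2$, with $i<j$. Define smooth positive functions $a_k$, for $k\in\Lambda$, by
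$$a_{e_i}^2=\frac\rho n-R_{ii},\qquad a^2_{(e_i\pm e_j)/\sqrt2}=\frac\rho n\mp R_{ij},$$
with no summation over $i$. A direct computation gives
\begin{equation}\label{decomp}
\sum_{k\in\Lambda}a_k^2\,k\otimes k=\rho I-R,\qquad\sum_{k\in\Lambda}a_k^2=n\rho-\operatorname{tr}R\leq(n+1)\rho .
\end{equation}

We next define concentrated Mikado flows, as in \cite{MS,Luo}. Since $n\geq3$, generic translations give pairwise disjoint closed geodesics $\ell_k\subset\T^n$ with directions $k\in\Lambda$. For large $\mu$ their tubular neighbourhoods of radius $1/\mu$ are embedded and disjoint. For each $k$ choose a unit vector $k'\perp k$ and a nonzero smooth function $\phi_k$ with compact support in the unit ball of $k^\perp$. Let $y\in k^\perp$ be the normal coordinate around $\ell_k$. Set
$$\Phi_k:=\mu^{\frac{n-3}2}\phi_k(\mu y),\qquad\psi_k:=k'\cdot\D\Phi_k ,$$
extended by zero. The integral of $\psi_k^2$ is positive and independent of $\mu$, and we normalise $\phi_k$ so that it equals one. We have $k\cdot\D\Phi_k=k\cdot\D\psi_k=0$ and
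\begin{equation}\label{mikado}
\|\D^j\Phi_k\|_{L^r}\leq C\mu^{\,j-1-(n-1)(\frac1r-\frac12)},\qquad j=0,1,2,\quad1\leq r\leq2 .
\end{equation}

Let $\lambda$ be a positive integer. On each cube of side $1/\lambda$ the function $\psi_k^2(\lambda x)-1$ has mean zero, and its absolute value has mean at most $2$. Hence, for every Lipschitz function $\varphi$ on $\T^n$,
\begin{equation}\label{osc}
\left|\int_{\T^n}\varphi(x)\big(\psi_k^2(\lambda x)-1\big)\,dx\right|\leq\frac{C(n)}\lambda\|\D\varphi\|_{L^\infty},
\end{equation}
uniformly in $\mu$.

With the antisymmetric matrices $A_k=k\otimes k'-k'\otimes k$, define
$$w:=\frac1\lambda\sum_{k\in\Lambda}\dv\big(a_k\,\Phi_k(\lambda x)\,A_k\big).$$
Then $\dv w=0$, and $w=w_0+w_1$ with
$$w_0=\sum_{k\in\Lambda}a_k\,\psi_k(\lambda x)\,k,\qquad w_1=\frac1\lambda\sum_{k\in\Lambda}\Phi_k(\lambda x)\,A_k\D a_k .$$
The functions $\psi_k$ have disjoint supports and are constant in the direction $k$. By \eqref{decomp} we therefore have
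$$F:=\dv\big(w_0\otimes w_0-\rho I+R\big)=\sum_{k\in\Lambda}(k\cdot\D a_k^2)\big(\psi_k^2(\lambda x)-1\big)\,k .$$
Let $\mathcal R$ be the inverse divergence of appendix \ref{antidiv}. Then $(u+w,p-\rho,R')$ is an approximate solution, where
\begin{equation}\label{newR}
R':=\mathcal RF+\big(u\otimes w+w\otimes u\big)+\big(w\otimes w-w_0\otimes w_0\big).
\end{equation}
We choose first $\lambda$ and then $\mu$. In what follows, constants may depend on $u$, $R$ and $\rho$.

The operator $\mathcal R$ is convolution with an integrable kernel $K$, and $\|F\|_{L^1}\leq C$ uniformly in $\lambda$ and $\mu$. For any smooth kernel $K_0$, estimate \eqref{osc} gives $\|K_0\ast F\|_{L^\infty}\leq C(K_0)/\lambda$. Hence
$$\|\mathcal RF\|_{L^1}\leq C\|K-K_0\|_{L^1}+\frac{C(K_0)}\lambda .$$
By \eqref{decomp} and \eqref{osc} we also have $\|w_0\|_{L^2}^2\leq(n+1)\|\rho\|_{L^1}+C/\lambda$. Choose $K_0$ close to $K$ and then $\lambda$ large, so that
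\begin{equation}\label{first}
\|\mathcal RF\|_{L^1}\leq\frac\delta2,\qquad\|w_0\|_{L^2}^2\leq\frac32(n+1)\|\rho\|_{L^1}
\end{equation}
for all large $\mu$.

Now keep $\lambda$ fixed and write $\sigma=(n-1)(\frac1q-\frac12)$, so that $\sigma>s$ by \eqref{range}. From \eqref{mikado} we obtain
$$\|w_1\|_{L^2}\leq C\mu^{-1},\qquad\|w\|_{L^q}\leq C\mu^{-\sigma},\qquad\|w\|_{W^{1,q}}\leq C\mu^{1-\sigma}.$$
Interpolation gives $\|w\|_{W^{s,q}}\leq C\mu^{s-\sigma}$, which tends to zero as $\mu\to\infty$. The last two terms in \eqref{newR} are bounded in $L^1$ by
$$2\|u\|_{L^\infty}\|w\|_{L^1}+\|w_1\|_{L^2}\big(2\|w_0\|_{L^2}+\|w_1\|_{L^2}\big),$$
which also tends to zero. Together with \eqref{first}, this proves both estimates when $\mu$ is large.
\end{proof}

\appendix

\section{The pressure}\label{pressure}

We use the cube averages $F_h$ defined in section \ref{plines}.

\begin{lemma}\label{pbar}
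Let $(u,p)$ be a weak solution of \eqref{euler}. As $h\to0$, the functions $p_h$ converge locally in measure to a measurable function $\bar p$, which is finite almost everywhere. If $p\in L^1_{loc}$, then $\bar p=p$. If $f=0$ and $u\in L^3_{loc}$, then $p\in L^{3/2}_{loc}$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the fundamental solution of $-\Delta$, and for a matrix field $F$ put $\mathcal KF=\partial_i\partial_j\Gamma\ast F_{ij}$. By Calder\'on--Zygmund theory \cite[Chapter II]{Stein}, $\mathcal K$ is bounded on $L^r$ for $1<r<\infty$, and
$$|\{|\mathcal KF|>t\}|\leq\frac Ct\|F\|_{L^1}\qquad\text{for }F\in L^1\cap L^2 .$$

Let $V$ be open with compact closure in $U$, and let $\zeta\in C_c^\infty(U)$ equal one on $V$. Set $F=\zeta\,u\otimes u$. Taking the divergence of \eqref{euler} gives $-\Delta p=\partial_i\partial_j(u_iu_j)-\dv f$. Hence, as distributions in $V$,
$$p=\mathcal KF-\partial_i\Gamma\ast(\zeta f_i)+H,$$
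where $H$ is harmonic. The last two terms belong to $L^1_{loc}(V)$, so their averages converge in $L^1_{loc}(V)$.

The average of the first term is $\mathcal K(F_h)$. The fields $F_h$ are bounded, have compact support, and converge to $F$ in $L^1$. By the weak type inequality, $\mathcal K(F_h)$ is Cauchy in measure. This proves the first assertion.

The second assertion holds because $p_h\to p$ in $L^1_{loc}$ when $p\in L^1_{loc}$. The third follows from the boundedness of $\mathcal K$ on $L^{3/2}$.
\end{proof}

\section{Sobolev functions on lines and hyperplanes}\label{sobolev}

We use the following standard facts, see \cite[Chapter 2]{Ziemer}. Let $1\leq q<\infty$.
\begin{itemize}
\item A function in $W^{1,q}_{loc}$ has a locally absolutely continuous representative on almost every line parallel to a given axis. Its derivative along the line is the restriction of the weak partial derivative.
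\item Conversely, suppose that a locally integrable function has such representatives along almost every line parallel to $e_i$, and that their derivatives are the restrictions of a locally integrable function. Then the latter is its weak derivative in the direction $e_i$.
\item The restriction of a function in $W^{1,q}(\R^n)$ to almost every hyperplane orthogonal to $e_j$ belongs to $W^{1,q}(\R^{n-1})$. Its gradient is the restriction of the tangential part of the full gradient.
\item The gradient of a Sobolev function vanishes almost everywhere on its zero set. Composition with a Lipschitz map preserves $W^{1,q}_{loc}$.
\end{itemize}

\section{The inverse divergence}\label{antidiv}

For a smooth vector field $F$ on $\T^n$ with mean zero, set
$$\mathcal RF:=\D\Delta^{-1}F+(\D\Delta^{-1}F)^T-\D^2\Delta^{-2}\dv F .$$
This is a smooth symmetric matrix field, and
$$\dv\mathcal RF=F+\D\Delta^{-1}\dv F-\D\Delta^{-1}\dv F=F .$$
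The operator $\mathcal R$ is a Fourier multiplier whose symbol is smooth away from the origin and homogeneous of degree $-1$. Its kernel is therefore smooth away from $0\in\T^n$ and bounded by $C|x|^{1-n}$ near $0$. In particular it is integrable.

\end{document}
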